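\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{step}{Step}
\newtheorem*{theoremn}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Non-axisymmetric solitary waves for the three-dimensional Kadomtsev-Petviashvili and Gross-Pitaevskii equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
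\maketitle

\begin{abstract}
We construct infinitely many localised solitary waves for the KP-I equation in dimension three. They are not axisymmetric and their actions are unbounded, so that solitary waves are not unique. We deduce that the three-dimensional Gross-Pitaevskii equation has non-axisymmetric travelling waves of finite energy, whose number tends to infinity as the speed approaches the speed of sound.
\end{abstract}

\section{Introduction}

\subsection{Motivation and main results}

We consider the Kadomtsev-Petviashvili equation
\begin{equation}\label{KP}
\partial_t u+u\,\partial_1u+\partial_1^3u-\partial_1^{-1}\Delta_\perp u=0,\qquad x=(x_1,x_\perp)\in\R\times\R^2,
\end{equation}
which governs weakly nonlinear sound waves in media with positive dispersion. By scaling, the speed of a solitary wave may be taken equal to $1$. Its profile $v$ then solves
\begin{equation}\label{SW}
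-\Delta v+\partial_1^4v+\tfrac12\partial_1^2(v^2)=0.
\end{equation}
It is a critical point of the action $S$ on the energy space $Y$, where
$$S(v)=\frac12\|v\|_Y^2-\frac16\int_{\R^3}v^3,\qquad \|v\|_Y^2=\int_{\R^3}\Big(v^2+(\partial_1v)^2+|\partial_1^{-1}\nabla_\perp v|^2\Big).$$
A ground state is a non-trivial solitary wave of least action. A function is axisymmetric if it is invariant under the rotations about some line parallel to the axis $x_1$. The following facts are due to A. de Bouard and J.-C. Saut and, for the decay, to P. Gravejat.

\begin{theoremn}[\cite{dBS1,dBS2,Gr}]
Ground states exist. They are the minimisers of $S$ on the Nehari manifold $\{v\neq0:\ S'(v)v=0\}$, and they are axisymmetric. Every solitary wave is continuous, and is $O(|x|^{-3})$ at infinity.
\end{theoremn}

Gravejat also showed that, in dimensions two and three, the leading term of a solitary wave at infinity depends only on its action. He read this as evidence that non-trivial solitary waves are unique up to translations, and stated this as an open problem (see \cite{Gr}, after Theorem 2).

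In dimension two, the equation is integrable and the question is settled. There are rational solutions other than the lump \cite{PS}. Y. Liu, J. Wei and W. Yang \cite{LWY} proved that all the solutions of lump type are rational, and that the lump is the only ground state. These methods are not available in dimension three. To our knowledge, no solitary wave other than the ground states has been constructed there. Our main result gives infinitely many.

We write $x_\perp=(r\cos\theta,r\sin\theta)$, and we denote by $\Gamma_n$ the group generated by
$$\sigma:(x_1,x_2,x_3)\mapsto(x_1,x_2,-x_3)\quad\text{and}\quad\gamma_n:(x_1,r,\theta)\mapsto\Big(-x_1,r,\theta+\frac\pi n\Big).$$

\begin{theorem}\label{T1}
There exist $n_0\geq2$ and $A>0$ such that, for every integer $n\geq n_0$, equation \eqref{SW} has a solution $v_n\in Y$ which is $\Gamma_n$-invariant, is not axisymmetric, and satisfies
$$n/A\leq S(v_n)\leq An.$$
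In particular, \eqref{KP} has infinitely many solitary waves of speed $1$, no two of which differ by an isometry of $\R^3$.
\end{theorem}

The wave $v_n$ consists of concentric rings with radii of order $n$. The inner ring is a tube whose cross-section is close to the planar lump. It tends to shrink, and it is held open by a fixed number of outer rings. Each of these is made of $2n$ ground states arranged in a zigzag.

Equation \eqref{SW} is the transonic limit of the equation for the travelling waves of the Gross-Pitaevskii equation,
\begin{equation}\label{GP}
ic\,\partial_1\psi+\Delta\psi+\psi(1-|\psi|^2)=0\quad\text{in }\R^3.
\end{equation}
Here finite energy means that $\nabla\psi$ and $1-|\psi|^2$ belong to $L^2(\R^3)$. C.A. Jones and P.H. Roberts \cite{JR} computed numerically a branch of axisymmetric solutions for $0<c<\sqrt2$. Solutions were then constructed by minimisation in \cite{BOS,BGS}, and for every subsonic speed by M. Mari\c{s} \cite{Ma}. D. Chiron and M. Mari\c{s} \cite{CM} proved that the latter converge, after rescaling, to ground states of \eqref{SW} as $c\to\sqrt2$. Solutions with several coaxial vortex rings are constructed in \cite{AHLW}. J. Wei and W. Yao \cite{WY} showed that every subsonic solution of finite energy is asymptotically axisymmetric at infinity. To our knowledge, it was not known whether such a solution can fail to be axisymmetric.

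\begin{theorem}\label{T2}
For every $n\geq n_0$, there exists $c_n<\sqrt2$ with the following property. For $c_n<c<\sqrt2$, equation \eqref{GP} has a nowhere vanishing solution of finite energy whose modulus is $\Gamma_n$-invariant and is not axisymmetric. The number of these solutions, counted up to isometries and constant phase shifts, tends to $+\infty$ as $c\to\sqrt2$.
\end{theorem}

\begin{remark}
The uniqueness and the nondegeneracy of the three-dimensional ground states are open problems. We neither use nor prove them. We also leave open the analogue of Theorem \ref{T1} for the other power nonlinearities considered in \cite{Gr}. Our proof uses the quadratic nonlinearity through the planar lump, and through the identity between mass and action behind \cite[Theorem 2]{Gr}.
\end{remark}

\begin{remark}
The idea of balancing chains of bumps under opposite stresses comes from the work of M. Musso, F. Pacard and J. Wei \cite{MPW} on scalar field equations. In their setting the bump is nondegenerate, only neighbours interact, and repulsion is obtained by changing the sign of a bump. None of this is available for \eqref{SW}. Here repulsion comes from the change of sign of the far field computed in \cite{Gr}.
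\end{remark}

\subsection{Sketch of the proof of Theorem \ref{T1}}

Throughout, $\jp{x}=(1+|x|^2)^{1/2}$, and $A$ denotes a constant which may change from line to line. We set $v=2u$, so that $S(v)=4I(u)$ with $I(u)=\frac12\|u\|_Y^2-\frac13\int u^3$. From now on, ground states are understood in this normalisation, and $I_0$ is their action $I$. Equation \eqref{SW} becomes
\begin{equation}\label{conv}
u=K*u^2,\qquad\widehat K(\xi)=\frac{\xi_1^2}{|\xi|^2+\xi_1^4}\leq\min\Big\{1,\frac1{2|\xi|}\Big\}.
\end{equation}
Since $\|u\|_Y^2=(2\pi)^{-3}\int|\widehat u|^2/\widehat K$, we have $Y\subset H^{1/2}(\R^3)\subset L^3(\R^3)$, and $K*F\in Y$ for $F\in L^2(\R^3)$.

\subsubsection{A constrained convolution equation}

We need a slight refinement of the description of $K$ given in \cite{Gr}.

\begin{lemma}\label{L1}
The kernel $K$ is smooth outside the origin and belongs to $L^s(\R^3)$ for $1<s<5/3$. The function $\kappa=|K|+|x||\nabla K|$ is locally integrable. For every multi-index $\alpha$,
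$$\partial^\alpha(K-K_\infty)(x)=O(|x|^{-5-|\alpha|})\ \text{ as }|x|\to+\infty,\qquad\text{where}\quad K_\infty(x)=\frac{|x_\perp|^2-2x_1^2}{4\pi|x|^5}.$$
\end{lemma}

The interaction energy of two distant bumps is a positive multiple of $-K_\infty$. They attract each other in the transverse directions, and repel each other along $x_1$.

We work with three choices of a group $\Gamma$ and a cell $\Omega$:
\begin{itemize}
\item the \emph{simple} setting: $\Gamma=\{1,\sigma\}$ and $\Omega=\R^3$;
\item the \emph{periodic} setting: $\Gamma$ is generated by $\sigma$ and $\gamma(x)=(-x_1,x_2,x_3+\ell)$, and $\Omega=\{|x_3|<\ell/2\}$;
\item the \emph{circular} setting: $\Gamma=\Gamma_n$, $\gamma=\gamma_n$ and $\Omega=\{|\theta|<\pi/2n\}$.
\end{itemize}
In the last two, $\Omega$ is a fundamental domain for the group generated by $\gamma$.

A \emph{frame} consists of a setting, a $\Gamma$-invariant positive measure $\mu$, and a finite family $G=(G_\alpha)$ of smooth $\Gamma$-invariant functions. We write $d(x)=\operatorname{dist}(x,\supp\mu)$. We require that $\Omega\cap\supp\mu$ is covered by $A$ balls of radius $A$, that $G$ has bounded derivatives of all orders and is supported in $\{d\leq A\}$, and that
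$$\mu(B(x,\rho))\leq A\rho\quad(x\in\R^3,\ \rho\geq1),\qquad\mu(B(x,1))\geq1/A\quad(x\in\supp\mu).$$
In a family of frames, these bounds and the number of functions $G_\alpha$ are understood to be uniform. We introduce the weights
$$\omega_s(x)=\int\jp{x-y}^{-s}\,d\mu(y),$$
and the space $X$ of continuous $\Gamma$-invariant functions with finite norm $\|u\|_X=\sup|u|/\omega_3$.

\begin{lemma}\label{L2}
For $s\in\{3,4\}$ and $\rho\geq1$,
\begin{gather}
A^{-1}\jp d^{-s}\leq\omega_s\leq A\jp d^{1-s},\qquad\omega_3^2\leq A\jp d^{-1}\omega_4,\qquad\kappa*\omega_4\leq A\omega_3,\label{weights}\\
\int_{|x-y|\geq\rho}\kappa(x-y)\,\omega_4(y)\,dy\leq A\rho^{-2}.\label{tail}
\end{gather}
The functions $K*f$ with $|f|\leq\omega_4$ are uniformly bounded and equicontinuous. If such functions $f_k$ converge locally uniformly to $f$, then $K*f_k\to K*f$ locally uniformly. This remains true when the frame depends on $k$ and is translated.
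\end{lemma}

Given a frame and a vector $a$, we replace \eqref{conv} by the following problem for $u\in X$ and a vector of Lagrange multipliers $\lambda$:
\begin{equation}\label{P}
u=K*F,\qquad F=u^2+\lambda\cdot G,\qquad\int_\Omega Gu=a.
\end{equation}
We write it as $\Phi(u,\lambda)=(u-K*F,\ \int_\Omega Gu-a)=0$. By \eqref{weights}, $\Phi$ is a continuous polynomial map of degree two. A solution is \emph{nondegenerate} if $\Phi'$ is invertible at this solution.

\begin{lemma}\label{L3}
The derivative $\Phi'(u,\lambda)$ is invertible as soon as it is injective. Moreover, consider a family of problems \eqref{P}, depending on a large parameter $k$ and on auxiliary parameters. Let $(U,\Lambda)$ be bounded, with $\|\Phi(U,\Lambda)\|\leq\eps_k$ and $\eps_k\to0$. Assume the following.
\begin{itemize}
\item[$(*)$] Along any sequence of parameters with $k\to+\infty$, if $(w,\nu)$ is bounded and $\Phi'(U,\Lambda)(w,\nu)\to0$ in norm, then $\nu\to0$ and $\sup_{\{d\leq\rho\}}|w|\to0$ for every $\rho$.
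\end{itemize}
Then there is $\rho_0>0$ such that, for $k$ large, \eqref{P} has exactly one solution within distance $\rho_0$ of $(U,\Lambda)$. It is nondegenerate, and it lies within distance $A\eps_k$ of $(U,\Lambda)$.
\end{lemma}

All the forces are computed from one identity. For a solution of \eqref{P} and a smooth vector field $Z$ with bounded derivative, we define
$$\cV(Z)=\frac13\int_\Omega u^3\dv Z+\frac12\int_\Omega\int_{\R^3}\big(Z(x)-Z(y)\big)\cdot\nabla K(x-y)\,F(x)F(y)\,dy\,dx.$$

\begin{lemma}\label{L4}
A solution of \eqref{P} is smooth, and $|\partial^\alpha u|\leq A_\alpha\omega_3$. If $Z$ is $\Gamma$-equivariant, then
\begin{equation}\label{virial}
\cV(Z)=\lambda\cdot\int_\Omega G\,(Z\cdot\nabla u).
\end{equation}
Let $T$ be a $\Gamma$-invariant set. Restricting all the variables of integration to $T$ changes $\cV(Z)$ by at most
\begin{equation}\label{loc}
A\|\nabla Z\|_{L^\infty}\int_{\Omega\setminus T}\omega_3^3.
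\end{equation}
In the periodic setting, \eqref{loc} also holds when $Z-x_3e_3$ is equivariant. The constants depend only on the bounds for the frame and for $(u,\lambda)$.
\end{lemma}

For a periodic solution with $\lambda=0$, we define the \emph{tension}
$$\tau(u)=-\cV(x_3e_3)/\ell.$$
Formally, this is the derivative of the action per cell with respect to $\ell$.

The multipliers will be removed by a topological argument. Let $\cB$ be a compact convex polytope with non-empty interior, and let $\cM$ be a finite product of compact manifolds with (possibly empty) boundary. A covector at a point of $\cB\times\cM$ is \emph{of saddle type} if it is non-positive on the directions $(z,0)$ which point into $\cB$, and non-negative on the directions $(0,z)$ which point into $\cM$. This is a closed condition. At an interior point, it means that the covector vanishes.

\begin{lemma}\label{L5}
For every $E\in C^1(\cB\times\cM)$, there is a point at which $dE$ is of saddle type.
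\end{lemma}

\subsubsection{Periodic solutions with tensions of both signs}

We first embed the possibly degenerate ground states in a finite-dimensional family.

\begin{prop}\label{P1}
There exist $g\in C_c^\infty(\R^3,\R^m)$, even in $x_3$, and an open subset $\cO$ of $\{a\in\R^m:a_1=a_2=0\}$, such that problem \eqref{P}, in the simple setting with $\mu=\delta_0$ and $G=g$, has an analytic family of nondegenerate solutions $(Q_a,\lambda(a))_{a\in\cO}$. Set
$$s(a)=I(Q_a),\qquad F_a=Q_a^2+\lambda(a)\cdot g,\qquad M_a=\int_{\R^3}F_a.$$
Then $ds=\sum_{\alpha\geq3}\lambda_\alpha(a)\,da_\alpha$. There are a compact manifold with boundary $\Sigma$ and numbers $t_-<1<t_+$ such that $\cA=\{tb:\ t_-\leq t\leq t_+,\ b\in\Sigma\}$ is contained in $\cO$, and the following holds.
\begin{itemize}
\item[(i)] The differential of $(t,b)\mapsto s(tb)$ is not of saddle type at any boundary point of $[t_-,t_+]\times\Sigma$.
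\item[(ii)] On $\cA$, we have $M_a\geq I_0/2$ and $Q_a(0)\geq1/2$, and the matrix $(\int g_\alpha\partial_\beta Q_a)_{1\leq\alpha,\beta\leq2}$ is invertible.
\item[(iii)] On $\cA$, we have $|M_a-I_0|\leq A|\lambda(a)|$, and $\int xF_a\to0$ as $\lambda(a)\to0$.
\end{itemize}
\end{prop}

We next place copies of $Q_a$ along a zigzag. In the periodic setting, let
\begin{equation}\label{zig}
z_k=\big((-1)^k\ell H/2,\,0,\,k\ell\big),\qquad\mu=\sum_{k\in\Z}\delta_{z_k},\qquad G(x)=\sum_{k\in\Z}g(\gamma^{-k}x-z_0).
\end{equation}
For a suitable aspect ratio $H$, repulsion prevails and the tension is negative.

\begin{prop}\label{P2}
There exist $0<H_-<H_+$ and $\tau_*>0$ such that, for $\ell$ large, $a=tb\in\cA$ and $H\in[H_-,H_+]$, problem \eqref{P} in the frame \eqref{zig} has a nondegenerate solution $(u,\lambda)$. It depends continuously on $(\ell,a,H)$ for locally uniform convergence, and it has the following properties.
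\begin{itemize}
\item[(i)] We have $\int_\Omega F\geq I_0/4$, $u(z_0)\geq1/3$ and $|u(z_0+\ell e_3)|\leq1/10$. The matrix $(\int_\Omega G_\alpha\partial_\beta u)_{1\leq\alpha,\beta\leq2}$ is invertible.
\item[(ii)] Assume that the covector
\begin{equation}\label{zeta}
\sum_{\alpha\geq3}\lambda_\alpha\,da_\alpha-\frac\ell2\Big(\lambda\cdot\int_\Omega G\,\partial_1u\Big)dH
\end{equation}
is of saddle type for $\cB=[t_-,t_+]\times[H_-,H_+]$ and $\cM=\Sigma$. Then $(t,H,b)$ is an interior point, $\lambda=0$, and, uniformly as $\ell\to+\infty$,
\begin{equation}\label{tension}
\tau(u)=-\tau_*\ell^{-4}+o(\ell^{-5}).
\end{equation}
\end{itemize}
\end{prop}

Positive tension is provided by the lump
$$q(x_1,x_2)=12\,\frac{3-x_1^2+x_2^2}{(3+x_1^2+x_2^2)^2},$$
which is a solution of \eqref{conv} independent of $x_3$. We use the following result of Y. Liu and J. Wei.

\begin{theoremn}[{\cite[Theorems 1 and 2]{LW}}]
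A smooth solution of $-\Delta w+\partial_1^4w+2\partial_1^2(qw)=0$ on $\R^2$ which tends to $0$ at infinity is a linear combination of $\partial_1q$ and $\partial_2q$. The operator $1-\partial_1^2+\partial_1^{-2}\partial_2^2-2q$ has Morse index one.
\end{theoremn}

We fix $g_0\in C_c^\infty(\R^2)$, even in $x_1$ and odd in $x_2$, such that $\int g_0\,\partial_2q\neq0$.

\begin{prop}\label{P3}
Consider the periodic setting, with $\mu$ the length measure on the axis $x_3$, $G=g_0(x_1,x_2)$ and $a=0$. There exists $\ell_*>0$ such that the solution $(q,0)$ of \eqref{P} is nondegenerate whenever $\ell\notin\ell_*\N$. Its tension is $\tau_0=\frac16\int_{\R^2}q^3>0$.
\end{prop}

We now make the two tensions cancel between two consecutive points of $\ell_*\N$. This is why we need the precision of \eqref{tension}. Let $\delta=\ell_*/8$, let $L\in\ell_*(\N+\frac12)$ be large, and set $J=\lfloor\tau_0L^4/\tau_*\rfloor$. Suppose that
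\begin{equation}\label{range}
|\ell_0-L|\leq2\delta,\qquad\ell_0\leq\ell_j\leq\ell_0+\delta\quad(1\leq j\leq J),
\end{equation}
and that $\tau_j$ is the tension of a solution as in Proposition \ref{P2} (ii), with $\ell=\ell_j$. By \eqref{tension},
$$\sum_{j=0}^J\tau_j=\frac{4\tau_0}L\Big(\frac1J\sum_{j=1}^J\ell_j-L+o(1)\Big)\quad\text{as }L\to+\infty.$$
We can therefore fix $L$ and $J$, once and for all, so that in this situation
\begin{equation}\label{signs}
\tau_j<0\ \text{ for }j\geq1,\qquad\text{and}\qquad\pm\sum_{j=0}^J\tau_j>0\ \text{ if }\ell_0=L\pm2\delta.
\end{equation}

\subsubsection{Concentric rings}

The remaining large parameter is $n$, and constants may now depend on $L$ and $J$. Set $D=n^{1/4}$. Our set of parameters is $\cP_n=\cB\times\cM$, where
\begin{align*}
\cB&=\Big\{(D_1,\dots,D_J):\ D_j\geq D,\ \sum_jD_j\leq\frac{\delta n}\pi\Big\}\times\big([t_-,t_+]\times[H_-,H_+]\big)^J,\\
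\cM&=[L-2\delta,L+2\delta]\times\Sigma^J.
\end{align*}
To a point $p=\big((D_j),(t_j,H_j);\ell_0,(b_j)\big)$, we associate
$$r_0=n\ell_0/\pi,\qquad r_j=r_{j-1}+D_j,\qquad\ell_j=\pi r_j/n,\qquad a^j=t_jb_j,\qquad z^j=(\ell_jH_j/2,\,r_j,\,0).$$
Then \eqref{range} holds. In the circular setting, let $\mu$ be the length measure on the $J+1$ circles $\{x_1=0,\ r=r_j\}$. Let $a=(0,a^1,\dots,a^J)$ and $G=(G^0,\dots,G^J)$, where
$$G^0(x)=g_0(x_1,r-r_0),\qquad G^j(x)=\sum_{k=0}^{2n-1}g(\gamma_n^{-k}x-z^j)\quad(j\geq1).$$
We write $\lambda=(\lambda^0,\dots,\lambda^J)$ accordingly. For $j\geq1$, we denote by $(\bar u^j,\bar\lambda^j)$ the solution of Proposition \ref{P2} with parameters $(\ell_j,a^j,H_j)$. We also set $(\bar u^0,\bar\lambda^0)=(q,0)$.

\begin{prop}\label{P4}
For $n$ large and $p\in\cP_n$, this problem \eqref{P} has a nondegenerate solution $(u,\lambda)$, which is smooth in $p$ and bounded uniformly in $(n,p)$. If $n\to+\infty$ along a sequence for which all the $\ell_j$, $a^j$, $H_j$ converge, then
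\begin{equation}\label{limit}
u(\cdot+r_je_2)\to\bar u^j\ \text{ in }C^1_{\rm loc}(\R^3),\qquad\lambda^j\to\bar\lambda^j\qquad(0\leq j\leq J),
\end{equation}
where the right-hand sides are taken at the limit parameters.
\end{prop}

It remains to choose $p$. We set $E(p)=I(u)/2n$.

\begin{prop}\label{P5}
For $n$ large, $dE$ is not of saddle type at any boundary point of $\cP_n$. Moreover, $\lambda=0$ at every interior critical point of $E$.
\end{prop}

There are three reasons for this. When a gap $D_j$ is equal to $D$, the attraction across it, of order $D^{-3}$, dominates the effect of curvature, of order $1/n$. When a gap is of order $n$, the rings outside it tend to expand, since their tension is negative. Finally, \eqref{signs} confines the common radius. Theorem \ref{T1} then follows from Lemma \ref{L5}.

\subsection{Plan of the paper}

Section \ref{S2} contains the proofs of Lemmas \ref{L1} to \ref{L5}. In Section \ref{S3}, we treat in turn the ground states, the zigzag chains, the lump and the rings, and we prove Theorem \ref{T1}. Section \ref{S4} is devoted to Theorem \ref{T2}.

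\section{Main properties of the constrained equation}\label{S2}

\subsection{Estimates for the kernel and the weights}

\begin{proof}[Proof of Lemma \ref{L1}]
By \cite[Corollary 1]{Gr}, $K\in L^s(B(0,1))$ for $s<5/3$, and $|x||\nabla K|\in L^1(B(0,1))$. For $|\xi|\geq1$, we have
$$|\partial^\beta\widehat K(\xi)|\leq A_\beta(|\xi|^2+\xi_1^4)^{-(2+|\beta|)/4}\leq A_\beta|\xi|^{-|\beta|/2}.$$
Hence the high-frequency part of $K$ is smooth outside the origin, and it decays rapidly with all its derivatives. The same holds for the kernel with symbol $\xi_1^2/|\xi|^2$, which is equal to $-\partial_1^2(4\pi|x|)^{-1}=K_\infty$ outside the origin. For $|\xi|\leq2$, the difference of the symbols,
$$h(\xi)=-\frac{\xi_1^6}{|\xi|^2(|\xi|^2+\xi_1^4)},$$
satisfies $|\partial^\beta h|\leq A_\beta|\xi|^{2-|\beta|}$. Its dyadic piece at frequency $2^{-j}$ contributes at most $A2^{-j(5+|\alpha|)}\jp{2^{-j}x}^{-6-|\alpha|}$ to $\partial^\alpha(K-K_\infty)$. We conclude by summing over $j\geq0$.
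\end{proof}

\begin{proof}[Proof of Lemma \ref{L2}]
The upper bound on $\mu$ gives $\int_{|x-y|\geq\rho}\jp{x-y}^{-s}d\mu(y)\leq A\jp\rho^{1-s}$ for $\rho\geq0$. With the lower bound on $\mu$, this proves the first estimate in \eqref{weights}. It also gives
$$\omega_3(x)^2\leq2\int\jp{x-y}^{-3}\int_{|x-z|\geq|x-y|}\jp{x-z}^{-3}\,d\mu(z)\,d\mu(y)\leq A\omega_5(x)\leq A\jp{d(x)}^{-1}\omega_4(x).$$
Since $\kappa$ is locally integrable and is $O(|x|^{-3})$ at infinity, we have $\kappa*\jp\cdot^{-4}\leq A\jp\cdot^{-3}$. This yields the third estimate. Next, $\int_{B(x,\rho)}\omega_4\leq A\rho$ for $\rho\geq1$, and \eqref{tail} follows by summing over dyadic annuli. By \eqref{tail}, the last assertions reduce to the same ones for the integrable kernel $K1_{B(0,\rho)}$, for which they are clear.
\end{proof}

\subsection{Solutions near an approximate solution}

\begin{proof}[Proof of Lemma \ref{L3}]
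For $u,w\in X$ and $\rho\geq1$, estimates \eqref{weights} give
\begin{equation}\label{near}
\|K*(uw)\|_X\leq A\|u\|_X\Big(\rho^{-1}\|w\|_X+A_\rho\sup_{\{d\leq\rho\}}|w|\Big).
\end{equation}
The set $\{d\leq\rho\}$ is compact modulo $\Gamma$. By \eqref{near} and the equicontinuity in Lemma \ref{L2}, the square of the operator $w\mapsto K*(uw)$ is compact. Hence $({\rm Id}-\Phi')^2$ is compact, and the Fredholm alternative holds for $\Phi'$.

Now let $(w,\nu)$ be as in $(*)$. Since $w=K*(2Uw+\nu\cdot G)+o(1)$ in $X$, we deduce from \eqref{near} that $\|w\|_X\to0$. Therefore $\Phi'(U,\Lambda)$ has a uniformly bounded inverse for $k$ large. As $\Phi''$ is uniformly bounded, the contraction principle completes the proof.
\end{proof}

\subsection{The virial identity}

\begin{proof}[Proof of Lemma \ref{L4}]
We split $K$ by a smooth cut-off supported in $B(0,1)$. By \eqref{conv}, the Fourier transform of the inner part is $O(\jp\xi^{-1})$. All the derivatives of the outer part are $O(\jp x^{-3})$. Hence
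$$\|u\|_{H^{k+1}(B(x,1))}\leq A_k\|F\|_{H^k(B(x,3))}+A_k\omega_3(x).$$
On a ball, $\|u^2\|_{H^k}\leq A_k\|u\|_{L^\infty}\|u\|_{H^k}$. The bounds on $\partial^\alpha u$ follow by induction on $k$.

If $f(\gamma x,\gamma y)=f(x,y)$, then $\int_\Omega\int_{\R^3}f(x,y)\,dy\,dx$ is unchanged when the arguments of $f$ are exchanged. Let $K_\eps=K\chi(\cdot/\eps)$, where $\chi$ is smooth and radial, vanishes near $0$, and is equal to $1$ outside $B(0,1)$. Since $\nabla K_\eps$ is odd, we obtain for an equivariant field $Z$
$$\int_\Omega F\,Z\cdot\nabla(K_\eps*F)=\frac12\int_\Omega\int_{\R^3}\big(Z(x)-Z(y)\big)\cdot\nabla K_\eps(x-y)F(x)F(y)\,dy\,dx.$$
As $|x||\nabla K_\eps|\leq A\kappa$, we can let $\eps\to0$ by dominated convergence. The left-hand side tends to
$$\int_\Omega F\,Z\cdot\nabla u=-\frac13\int_\Omega u^3\dv Z+\lambda\cdot\int_\Omega G\,(Z\cdot\nabla u),$$
where the boundary terms cancel by equivariance. This is \eqref{virial}. Estimate \eqref{loc} follows from the same exchange of variables, and from the bounds $|F|\leq A\omega_3^2$ and $\kappa*|F|\leq A\omega_3$.
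\end{proof}

\subsection{Existence of points of saddle type}

\begin{proof}[Proof of Lemma \ref{L5}]
We use the retraction argument of T. Wa\.zewski \cite{Wa}. Suppose that there is no such point. Then, at each point, there is a vector $(z,z')$ with $dE(z,z')<0$, such that $-z$ points into $\cB$ and $z'$ points into $\cM$. After a small perturbation, both point strictly inwards. These conditions are open and convex, so a partition of unity gives a smooth vector field which satisfies them everywhere.

Along its flow, $E$ decreases at a uniform rate, and no orbit leaves through $\cB\times\partial\cM$. Thus every orbit reaches $\partial\cB\times\cM$ in finite time. The field points strictly outwards there, so this time depends continuously on the initial point. Fix $y\in\cM$, and send $x\in\cB$ to the first component of the exit point of $(x,y)$. This is a retraction of $\cB$ onto $\partial\cB$, which contradicts Brouwer's theorem.
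\end{proof}

\section{Construction of the solitary waves}\label{S3}

\subsection{Reduction near the ground states}

\begin{proof}[Proof of Proposition \ref{P1}]
Let $\cG$ be the set of ground states $Q$ with $\widehat Q\geq0$.

\setcounter{step}{0}
\begin{step}
Every ground state is a translate of an element of $\cG$, and $\cG$ is compact in $Y$. Each $Q\in\cG$ is even in each variable, attains its maximum only at $0$, and satisfies $Q(0)\geq1$ and $\widehat Q>0$ almost everywhere.
\end{step}

We use Fourier rearrangement, in the spirit of \cite{LS}. Let $Q$ be a ground state. Replacing $\widehat Q$ by $|\widehat Q|$ preserves the norm and does not decrease $\int Q^3$. Since ground states maximise $\int u^3/\|u\|_Y^3$, this integral is unchanged, and the new function is a ground state. Thus $|\widehat Q|=(2\pi)^{-3}\widehat K\,(|\widehat Q|*|\widehat Q|)$. The set where the continuous function $|\widehat Q|*|\widehat Q|$ is positive is therefore a neighbourhood of $0$ which is stable under addition. It is equal to $\R^3$, so $\widehat Q\neq0$ almost everywhere. The equality of the cubic integrals now shows that $\varphi=\widehat Q/|\widehat Q|$ satisfies $\varphi(\xi+\xi')=\varphi(\xi)\varphi(\xi')$ almost everywhere. Hence $\varphi$ is a character, and $Q$ is a translate of an element of $\cG$.

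Let $Q\in\cG$. It is even and continuous, and $\widehat Q>0$, so $|Q(x)|<Q(0)$ for $x\neq0$. Its axis of symmetry thus passes through $0$, and $Q$ is even in each variable. The inequality $\int Q^2\leq\|Q\|_Y^2=\int Q^3$ gives $Q(0)\geq1$.

The set $\cG$ is bounded in $L^3$. By \eqref{conv}, Lemma \ref{L1} and repeated use of Young's inequality, it is bounded in $L^6$. Since $K\in L^{3/2}$, it is then uniformly bounded and equicontinuous. A weak limit $Q$ of elements of $\cG$ is therefore a solution with $Q(0)\geq1$ and $\widehat Q\geq0$. Its norm is at least that of a ground state, so the convergence is strong.

\begin{step}
Construction of the family $Q_a$.
\end{step}

Let $g_1=\partial_1\chi$ and $g_2=\partial_2\chi$, where $\chi\in C_c^\infty(\R^3)\setminus\{0\}$ is radial and $\widehat\chi\geq0$. For $Q\in\cG$, we have $\int g_1Q=\int g_2Q=0$, and the matrix
\begin{equation}\label{matrix}
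\int g_\alpha\partial_\beta Q=(2\pi)^{-3}\int\xi_\alpha\xi_\beta\,\widehat\chi\,\widehat Q\qquad(1\leq\alpha,\beta\leq2)
\end{equation}
is positive definite. We add test functions $g_3,\dots,g_m$, even in $x_3$, so that the $g_\alpha$ are linearly independent and
\begin{equation}\label{coer}
\int|Q|w^2\leq\frac14\|w\|_Y^2\quad\text{for }Q\in\cG,\ \ w\in Y_0=\Big\{w\in Y:\ w\circ\sigma=w,\ \int gw=0\Big\}.
\end{equation}
This is possible because $\cG$ is compact, and because $\int|Q|w_k^2\to0$ when $w_k\rightharpoonup0$ in $Y$.

Each $Q\in\cG$ belongs to $X$ by \cite{Gr}. If $(w,\nu)$ is in the kernel of $\Phi'(Q,0)$, then $w\in Y_0$ and $\|w\|_Y^2=2\int Qw^2$. So $w=0$, and then $\nu=0$. By Lemma \ref{L3} and the implicit function theorem, there is an analytic branch of solutions through $(Q,0)$, parametrised by $a$.

Two solutions $u$, $\tilde u$ with the same $a$, both within $L^\infty$-distance $1/8$ of $\cG$, are equal. Indeed, $w=u-\tilde u$ belongs to $Y_0$, and $\|w\|_Y^2=\int(u+\tilde u)w^2\leq\frac34\|w\|_Y^2$. The local branches therefore agree. They define $(Q_a,\lambda(a))$ on a neighbourhood $\cO$, in $\{a_1=a_2=0\}$, of the compact set $\cA_0=\{\int gQ:\ Q\in\cG\}$. The formula for $ds$ follows from $I'(Q_a)w=\lambda(a)\cdot\int gw$.

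If $\cO$ is small, then $Q_a$ is a ground state only for $a\in\cA_0$. Indeed, let $Q_a=Q(\cdot-y)$ with $Q\in\cG$. The point $y$ is the only maximum point of $Q_a$. Hence $y_3=0$, and $y\to0$ as $a$ approaches $\cA_0$. The conditions $a_1=a_2=0$ and the invertibility of \eqref{matrix} then force $y=0$.

\begin{step}
Proof of (i).
\end{step}

Let $a\in\cA_0$, $Q=Q_a$ and $w=\partial_tQ_{ta}|_{t=1}$. Then $w-Q\in Y_0$, and $w$ is orthogonal to $Y_0$ for the form $I''(Q)$. This form is non-negative on $Y_0$ by \eqref{coer}, so
$$\partial_t^2s(ta)|_{t=1}=I''(Q)(w,w)\leq I''(Q)(Q,Q)=-\|Q\|_Y^2<0.$$
Near $\cA_0$, the set $\mathcal N=\{a\cdot\nabla s(a)=0\}$ is thus a hypersurface transverse to the rays. Since $a\cdot\nabla s(a)=I'(Q_a)Q_a$, it corresponds to the Nehari manifold. Hence $s\geq I_0$ on $\mathcal N$, with equality exactly on $\cA_0$. Moreover, the gradient inequality of S. \L ojasiewicz \cite{Lo} for the analytic function $s$ gives
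\begin{equation}\label{Loj}
|s(a)-I_0|\leq A|\nabla s(a)|\quad\text{near }\cA_0.
\end{equation}
It follows that, near $\cA_0$, the critical points of $s$ and of $s|_{\mathcal N}$ are exactly the points of $\cA_0$.

For $\eps>0$ small, $\Sigma=\{a\in\mathcal N:\ s(a)\leq I_0+\eps\}$ is therefore a compact manifold with boundary, as close to $\cA_0$ as we wish. On $\partial\Sigma$, the function $s$ strictly decreases in an inward direction. This remains true for $b\mapsto s(tb)$ if $t_\pm$ are close to $1$. Finally, $\pm\partial_ts(tb)<0$ at $t=t_\pm$, by strict concavity along the rays. This proves (i).

\begin{step}
Proof of (ii) and (iii).
\end{step}

We apply \eqref{virial} with $Z=(x_1,2x_\perp)$. The Fourier transform of $Z\cdot\nabla K$ is $-3\widehat K-2\widehat K^2$, so
$$\frac53\int Q_a^3-\frac32\int Q_aF_a-\int Q_a^2=O(|\lambda(a)|).$$
Since $\|Q_a\|_Y^2=\int Q_aF_a=\int Q_a^3+\lambda(a)\cdot a$, this means that $M_a=s(a)+O(|\lambda(a)|)$. With \eqref{Loj}, we obtain the first part of (iii). If $\lambda(a)\to0$, then $a$ approaches $\cA_0$, where $F_a$ is even. This gives the second part. Finally, (ii) holds on $\cA_0$ with strict inequalities, so it holds on $\cA$ if this set is close enough to $\cA_0$.
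\end{proof}

\subsection{Zigzag chains}

\begin{proof}[Proof of Proposition \ref{P2}]
The points \eqref{zig} satisfy
\begin{equation}\label{Psi}
\sum_{k\geq1}K_\infty(z_k-z_0)=-\frac{\Psi(H)}{4\pi\ell^3},\qquad\Psi(H)=\sum_{k\geq1,\ k\text{ odd}}\frac{2H^2-k^2}{(H^2+k^2)^{5/2}}-\frac{\zeta(3)}8.
\end{equation}

\setcounter{step}{0}
\begin{step}
Choice of $H_\pm$.
\end{step}

The function $\Psi$ is analytic, and it is negative at $0$ and at infinity. The term of index $k$ is at least $-k^{-3}$, and the sum of $k^{-3}$ over the odd integers $k\geq5$ is at most $\frac12\int_4^\infty t^{-3}dt=\frac1{64}$. Hence
$$\Psi\big(\sqrt{3/2}\big)\geq2\Big(\frac25\Big)^{5/2}-6\Big(\frac2{21}\Big)^{5/2}-\frac1{64}-\frac{\zeta(3)}8>0.202-0.017-0.016-0.151>0.$$
So $\Psi$ has a positive maximum at some $H_*>0$. By analyticity, there are $0<H_-<H_*<H_+$ such that
\begin{equation}\label{Hpm}
\Psi'(H_-)>0>\Psi'(H_+),\qquad|\Psi(H)-\Psi(H_*)|\leq A|\Psi'(H)|\ \text{ on }[H_-,H_+].
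\end{equation}
We set $\tau_*=3I_0^2\Psi(H_*)/4\pi$.

\begin{step}
Construction of the solution, and proof of (i).
\end{step}

Let $U=\sum_kU_k$, where $U_k(x)=Q_a(\gamma^{-k}x-z_0)$, and let $\Lambda=\lambda(a)$. If $j\neq k$ and $|x-z_j|\geq|x-z_k|$, then $|x-z_j|\geq|j-k|\ell/2$, so that
$$|U_j(x)U_k(x)|\leq A\,\ell^{-2}|j-k|^{-2}\jp{x-z_k}^{-4}.$$
Therefore $|U^2-\sum_kU_k^2|\leq A\ell^{-2}\omega_4$. We also have $\int_\Omega GU=a+O(\ell^{-3})$. Thus $\|\Phi(U,\Lambda)\|\leq A\ell^{-2}$.

To check $(*)$, we translate $z_0$ to the origin and use Lemma \ref{L2}. Along a subsequence, $a$ and $\nu$ converge, and $w$ converges locally uniformly to a function which is even in $x_3$ and is $O(\jp x^{-3})$. The limit of $(w,\nu)$ is in the kernel of $\Phi'(Q_a,\lambda(a))$, so it vanishes. Lemma \ref{L3} now gives a nondegenerate solution with
\begin{equation}\label{close}
|u-U|\leq A\ell^{-2}\omega_3,\qquad|\lambda-\lambda(a)|\leq A\ell^{-2},\qquad\Big|F-\sum_kF_a(\gamma^{-k}\cdot-z_0)\Big|\leq A\ell^{-2}\omega_4.
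\end{equation}
When the parameters converge, any limit of these solutions again satisfies \eqref{close}. Continuity thus follows from Lemma \ref{L2} and uniqueness. Assertion (i) follows from \eqref{close} and Proposition \ref{P1} (ii).

\begin{step}
Expansion of the forces.
\end{step}

We consider two fields, $Z^1=\varphi_1(x_3)e_1$ and $Z^3=\varphi_3(x_3)e_3$, with $|\varphi_1'|+|\varphi_3'|\leq A$. The function $\varphi_1$ is even, is equal to $\ell/2$ on $[-\ell/4,\ell/4]$, and satisfies $\varphi_1(\cdot+\ell)=-\varphi_1$. The function $\varphi_3$ is odd, vanishes on $[-\ell/4,\ell/4]$, and satisfies $\varphi_3(\cdot+\ell)=\varphi_3+\ell$. Then $Z^1$ and $Z^3-x_3e_3$ are equivariant.

Let $Z$ be one of these two fields. It is equal to a constant $Z_k$ on $B_k=B(z_k,\ell/4)$. We apply \eqref{loc} with $T=\bigcup_kB_k$. Since $\int_{\Omega\setminus T}\omega_3^3\leq A\ell^{-6}$ by scaling, we obtain
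$$\cV(Z)=\frac12\sum_{k\neq0}(Z_0-Z_k)\cdot\int_{B_0}\int_{B_k}\nabla K(x-y)F(x)F(y)\,dy\,dx+O(\ell^{-6}).$$
For $x\in B_0$ and $y\in B_k$, set $h=(x-z_0)-(y-z_k)$. By Lemma \ref{L1},
$$\nabla K(x-y)=\nabla K_\infty(z_0-z_k)+\nabla^2K_\infty(z_0-z_k)h+O\big(\jp h^2|k\ell|^{-6}\big).$$
On $B_0$, we have $|F|\leq A\jp{x-z_0}^{-6}$, so the second moments of $|F|$ are bounded. By \eqref{close},
$$\int_{B_0}F=M_a+O(\ell^{-2}),\qquad\int_{B_0}(x-z_0)F=\int xF_a+O(\ell^{-2}\ln\ell).$$
With $\mathcal R=\ell^{-4}|\int xF_a|+\ell^{-5}$, it follows that
$$\cV(Z)=M_a^2\sum_{k\geq1}(Z_k-Z_0)\cdot\nabla K_\infty(z_k-z_0)+O(\mathcal R).$$
The sum is the derivative of the left-hand side of \eqref{Psi} when each $z_k$ moves with velocity $Z_k$. This derivative is $\partial_H$ for $Z^1$. For $Z^3$, it is $\ell\partial_\ell$ at fixed $\ell H$. Thus
\begin{equation}\label{forces}
\cV(Z^1)=-\frac{M_a^2\,\Psi'(H)}{4\pi\ell^3}+O(\mathcal R),\qquad\cV(Z^3)=\frac{M_a^2\big(3\Psi(H)+H\Psi'(H)\big)}{4\pi\ell^3}+O(\mathcal R).
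\end{equation}

\begin{step}
Proof of (ii).
\end{step}

The first term of \eqref{zeta} is $ds+O(\ell^{-2})$. By Proposition \ref{P1} (i) and compactness, $(t,b)$ is an interior point if $\ell$ is large. Hence $\lambda_\alpha=0$ for $\alpha\geq3$.

By \eqref{virial}, the coefficient of $dH$ in \eqref{zeta} is $-\cV(Z^1)$. By \eqref{Hpm} and \eqref{forces}, it is positive at $H_-$ and negative at $H_+$. So $H$ is interior, and $\lambda\cdot\int_\Omega G\,\partial_1u=0$. Identity \eqref{virial} with $Z=e_2$ also gives $\lambda\cdot\int_\Omega G\,\partial_2u=0$. By (i), we conclude that $\lambda=0$.

Now $\lambda(a)=O(\ell^{-2})$ by \eqref{close}. Proposition \ref{P1} (iii) gives $M_a=I_0+O(\ell^{-2})$ and $\mathcal R=o(\ell^{-4})$. Since $\cV(Z^1)=0$, we obtain $\Psi'(H)=o(1/\ell)$, and then $\Psi(H)=\Psi(H_*)+o(1/\ell)$ by \eqref{Hpm}. Finally, $\cV(x_3e_3)=\cV(Z^3)$ by \eqref{virial}, because $\lambda=0$. Hence \eqref{tension} follows from \eqref{forces}.
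\end{proof}

\subsection{The straight lump}

\begin{proof}[Proof of Proposition \ref{P3}]
For $k\geq0$, let $\mathcal Q_k$ be the quadratic form of the operator
$$\mathcal L_k=1-\partial_1^2+\partial_1^{-2}(\partial_2^2-k^2)-2q$$
on $L^2(\R^2)$. It is strictly increasing in $k$, and its domain is the same for all $k>0$. There is at most one $k>0$ for which $\mathcal L_k$ has a kernel. Indeed, let $w$ and $\tilde w$ be non-zero elements of the kernels for $k>\tilde k>0$. Then $\mathcal Q_{\tilde k}(w)<0$, so $w$ and $\tilde w$ span a plane on which $\mathcal Q_{\tilde k}\leq0$. The form $\mathcal Q_0$ is negative definite on this plane, which contradicts \cite{LW}. We set $\ell_*=\pi/k$ if such a $k$ exists, and $\ell_*=1$ otherwise.

Let $\ell\notin\ell_*\N$, and let $(w,\nu)$ be in the kernel of $\Phi'(q,0)$. The function $w$ is $2\ell$-periodic in $x_3$ and is $O(\jp{(x_1,x_2)}^{-2})$. For $j\neq0$, its Fourier coefficient $w_j\in L^2(\R^2)$ belongs to the kernel of $\mathcal L_{\pi|j|/\ell}$, so it vanishes. Hence $w$ is independent of $x_3$, and it is even in $x_1$. We multiply the equation $w=K*(2qw+\nu g_0)$ by $2q\,\partial_2q$ and integrate over $\R^2$. Since $\partial_2q=K*(2q\,\partial_2q)$, we find $\nu\int g_0\,\partial_2q=0$, so $\nu=0$. The function $w$ is smooth by \eqref{conv}, and it is a multiple of $\partial_2q$ by \cite{LW}. The constraint $\int g_0w=0$ gives $w=0$.

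Finally, $\int_\R x_3\partial_3K\,dx_3=-\int_\R K\,dx_3$. Therefore $\cV(x_3e_3)=(\frac13-\frac12)\,\ell\int_{\R^2}q^3$, and $\int q^3=\int q^2(K*q^2)>0$.
\end{proof}

\subsection{Bending the chains into rings}

\begin{proof}[Proof of Proposition \ref{P4}]
Let $d_j=|(x_1,r-r_j)|$, and let $\chi$ be a smooth function, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,+\infty)$. Since $\pi r_j/n=\ell_j$, the functions
$$\tilde u^j(x)=\chi(d_j/D)\,\bar u^j(x_1,r-r_j,r_j\theta)$$
are well defined and $\Gamma_n$-invariant. Since $|\bar u^j|\leq A\jp{(x_1,x_2)}^{-2}$, they are bounded in $X$. We set
$$\Lambda=(\bar\lambda^0,\dots,\bar\lambda^J),\qquad U=K*\Big(\sum_j(\tilde u^j)^2+\Lambda\cdot G\Big).$$

Consider a sequence $n\to+\infty$ along which the $\ell_j$, $a^j$, $H_j$ converge, and translate $r_je_2$ to the origin. The circle of index $j$ converges to the axis $x_3$, and the other circles go to infinity. The map $\gamma_n$ and the cell $\Omega$ converge to those of the periodic setting with $\ell=\ell_j$. By Lemma \ref{L2}, both $U$ and $\tilde u^j$ converge locally uniformly to $\bar u^j$. The function $U^2-\sum_j(\tilde u^j)^2$ thus tends to $0$ uniformly on each set $\{d\leq\rho\}$, and it is bounded by $A\jp d^{-1}\omega_4$. Moreover, $\int_\Omega GU-a\to0$. Hence $\|\Phi(U,\Lambda)\|\to0$. By compactness of the ranges of $\ell_j$, $a^j$, $H_j$, this convergence is uniform in $p$.

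Let $(w,\nu)$ be as in $(*)$. After the same translation, a subsequence of $(w,\nu^j)$ converges locally uniformly. The limit of $w$ has the symmetries of the periodic setting and is $O(\jp{(x_1,x_2)}^{-2})$, so it belongs to the corresponding space $X$. The limit pair is in the kernel of $\Phi'(\bar u^j,\bar\lambda^j)$. It vanishes by Proposition \ref{P2} if $j\geq1$. It vanishes by Proposition \ref{P3} if $j=0$, since $[L-2\delta,L+2\delta]$ does not meet $\ell_*\N$.

Lemma \ref{L3} now provides the solution, and \eqref{limit} follows with the help of Lemma \ref{L4}. For fixed $n$, the space $X$ does not depend on $p$, and its norm and $(U,\Lambda)$ depend continuously on $p$. The map $\Phi$ is smooth in $p$. By uniqueness and the implicit function theorem, so is $(u,\lambda)$.
\end{proof}

\subsection{Balancing the rings}

\begin{proof}[Proof of Proposition \ref{P5}]
For a $\Gamma_n$-invariant $w$, we have $I'(u)w=2n\,\lambda\cdot\int_\Omega Gw$. Differentiating the constraint, we obtain
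\begin{equation}\label{dE}
dE=\lambda\cdot\Big(da-\int_\Omega u\,dG\Big).
\end{equation}
We use $r_0,\dots,r_J$ as coordinates in place of $\ell_0,D_1,\dots,D_J$. For $j\geq1$ and $\alpha\geq3$, this gives
\begin{equation}\label{partials}
\begin{gathered}
\frac{\partial E}{\partial a^j_\alpha}=\lambda^j_\alpha,\qquad\frac{\partial E}{\partial H_j}=-\frac{\ell_j}2\,\lambda^j\cdot\int_\Omega G^j\partial_1u,\\
\frac{\partial E}{\partial r_j}=-\lambda^j\cdot\int_\Omega G^j\Big(\partial_2u+\frac{\pi H_j}{2n}\partial_1u\Big),\qquad\frac{\partial E}{\partial r_0}=-\lambda^0\int_\Omega G^0\Big(\partial_ru+\frac ur\Big).
\end{gathered}
\end{equation}
By \eqref{limit}, Proposition \ref{P2} (i) and the choice of $g_0$, the linear map $\lambda\mapsto dE$ defined by these formulae is invertible for $n$ large and every $p$. This proves the second assertion.

Suppose that the first assertion fails. Then there is a sequence $n\to+\infty$ of boundary points of $\cP_n$ at which $dE$ is of saddle type. We pass to subsequences freely, and we assume that all the $\ell_j$, $t_j$, $b_j$, $H_j$ converge.

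\setcounter{step}{0}
\begin{step}
The points $(t_j,H_j,b_j)$ are interior for $n$ large, and $\lambda\to0$.
\end{step}

By \eqref{limit} and \eqref{partials}, the part of $dE$ in the variables $(t_j,H_j,b_j)$ converges to the covector \eqref{zeta} of $\bar u^j$. This covector is therefore of saddle type. Proposition \ref{P2} (ii) shows that the limit point is interior and that $\bar\lambda^j=0$. Recall also that $\bar\lambda^0=0$. This proves the claim, and shows that the tensions $\tau_j=\tau(\bar u^j)$ satisfy \eqref{signs}.

It remains to study the radial forces $P_j=\sum_{i\geq j}\partial E/\partial r_i$. In the original coordinates,
$$P_0=\frac\pi n\frac{\partial E}{\partial\ell_0},\qquad P_j=\frac{\partial E}{\partial D_j}\quad(j\geq1).$$
We set $r_{-1}=0$ and $D_0=r_0$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,+\infty)$. For a given $j$, consider the equivariant field
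$$Z=\chi\Big(\frac{r-r_{j-1}}{D_j}\Big)e_r,\qquad e_r=(0,\cos\theta,\sin\theta).$$
On $\Omega\cap\supp G$, we have $e_r=e_2+O(1/n)$. Hence \eqref{virial}, \eqref{partials} and Step 1 give
\begin{equation}\label{Pj}
P_j=-\cV(Z)+O(|\lambda|/n)=-\cV(Z)+o(1/n).
\end{equation}
We will also use the bound
\begin{equation}\label{outer}
\int_{\Omega\cap\{d\geq\rho\}}\omega_3^3\leq A\rho^{-4}\qquad(1\leq\rho\leq n),
\end{equation}
which follows from $\omega_3\leq A\jp d^{-2}$.

\begin{step}
If $j\geq0$ and $D_j/n$ is bounded from below by a positive constant, then $nP_j\to\pi\sum_{i\geq j}\tau_i$.
\end{step}

In this case, the derivative of $nZ$ is uniformly bounded. By \eqref{loc}, \eqref{outer} and \eqref{tail}, we may restrict the integrals in $\cV(nZ)$ to $d(x)\leq\rho$ and $|x-y|\leq\rho$, with an error $O(\rho^{-2})$. Near the circles of index $i<j$, the field vanishes. For $i\geq j$, we have
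$$nZ(\cdot+r_ie_2)-ne_2\to\frac\pi{\ell_i}\,x_3e_3\quad\text{in }C^1_{\rm loc}(\R^3).$$
We let $n\to+\infty$, using \eqref{limit} and the local integrability of $\kappa$, and then $\rho\to+\infty$. By the definition of the tension, $\cV(nZ)\to-\pi\sum_{i\geq j}\tau_i$. We conclude by \eqref{Pj}.

\begin{step}
If $j\geq1$ and $D_j=D$, then $P_j>0$ for $n$ large.
\end{step}

Now $|\nabla Z|\leq A/D$. By \eqref{loc} and \eqref{outer}, we may restrict the integrals in $\cV(Z)$ to the tubes $T_i=\{d_i\leq D/4\}$, with an error $O(D^{-5})$. We have $Z=0$ on $T_i$ for $i<j$, and $Z=e_r$ on $T_i$ for $i\geq j$. On the union of the tubes, $e_r$ is Lipschitz with constant $A/n$. Thus the cubic term, and the pairs of tubes which lie on the same side of the gap, contribute $O(1/n)=O(D^{-4})$. By the symmetry in $x$ and $y$,
$$\cV(Z)=\sum_{i<j\leq k}\cV_{ik}+O(D^{-4}),\qquad\cV_{ik}=\int_{\Omega\cap T_k}\int_{T_i}e_r(x)\cdot\nabla K(x-y)F(x)F(y)\,dy\,dx.$$
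Let $R=r_k-r_i\geq D$. In this integral $|x-y|\geq R/2$, so $|\cV_{ik}|\leq AR^{-3}$ by \eqref{tail}. If $R/D\to+\infty$, this term is $o(D^{-3})$.

Assume instead that $R/D$ is bounded, so that $R/n\to0$. We translate $r_ke_2$ to the origin and divide lengths by $R$. Let $M_i>0$ be the integral of $(\bar u^i)^2$ over one periodic cell. The image of the measure $F1_{\Omega\cap T_k}dx$ converges to $M_k\delta_0$. The image of $R^{-1}F1_{T_i}dy$ converges to $M_i/\ell_i$ times the length measure on the line $\{y_1=0,\ y_2=-1\}$. By Lemma \ref{L1}, $R^4\nabla K(R\,\cdot)\to\nabla K_\infty$ locally uniformly outside the origin. By \eqref{tail}, the region $|x-y|\geq\rho R$ contributes $O(\rho^{-3})$ to $R^3\cV_{ik}$. Since $\int_\R K_\infty(0,x_2,t)\,dt=1/(2\pi x_2^2)$, we obtain
$$R^3\cV_{ik}\to\frac{M_iM_k}{\ell_i}\int_\R\partial_2K_\infty(0,1,t)\,dt=-\frac{M_iM_k}{\pi\ell_i}<0.$$
This case occurs at least for $(i,k)=(j-1,j)$. By \eqref{Pj}, $\liminf D^3P_j>0$.

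\begin{step}
Conclusion.
\end{step}

Suppose that $\sum_{j\geq1}D_j=\delta n/\pi$. Then $D_j\geq\delta n/(\pi J)$ for some $j\geq1$. Decreasing this $D_j$ is an inward direction of $\cB$, so $P_j\geq0$. This contradicts Step 2, because $\tau_i<0$ for $i\geq1$.

Hence $\sum_{j\geq1}D_j<\delta n/\pi$. Increasing any $D_j$ is then an inward direction, so $P_j\leq0$ for all $j\geq1$. By Step 3, $D_j>D$ for all $j\geq1$.

Finally, suppose that $\ell_0=L\pm2\delta$. The condition on $\cM$ gives $\pm P_0\leq0$. This contradicts Step 2 with $j=0$, in view of \eqref{signs}.

Together with Step 1, this shows that our points are interior, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $n$ be large. By Lemma \ref{L5} and Proposition \ref{P5}, $E$ has an interior critical point, and $\lambda=0$ there. Then $u=K*u^2$ and $u^2\in L^2(\R^3)$. So $v_n=2u$ belongs to $Y$ and solves \eqref{SW}.

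Let $\tilde z$ be the image of $z^1$ under the rotation of angle $\pi/n$ about the axis $x_1$. By Proposition \ref{P4} and Proposition \ref{P2} (i), we have for every $p\in\cP_n$
\begin{equation}\label{final}
u(z^1)-u(\tilde z)\geq\frac15,\qquad\frac nA\leq\int_{\R^3}u^2\leq An.
\end{equation}
So $v_n$ is not axisymmetric about the axis $x_1$. If it were axisymmetric about a different parallel line, then $\gamma_n^2$ and the rotations about this line would generate a non-trivial translation leaving $v_n$ invariant. This is impossible for a non-zero function in $L^2(\R^3)$. Finally, $S(v_n)=\frac23\|u\|_Y^2$, and $\int u^2\leq\|u\|_Y^2=\int u^3\leq A\int u^2$. The bounds on the action follow from \eqref{final}.
\end{proof}

\section{Travelling waves for the Gross-Pitaevskii equation}\label{S4}

We use the hydrodynamic form of \eqref{GP} and the transonic scaling of \cite{JR,CM}. In the plane, solutions were obtained by perturbation of the lump in \cite{LWWY}. We do not know that $v_n$ is a nondegenerate solution of \eqref{SW}, so we perturb the whole family of Proposition \ref{P4} instead.

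\begin{proof}[Proof of Theorem \ref{T2}]
We fix $n\geq n_0$. Constants may now depend on $n$.

\setcounter{step}{0}
\begin{step}
The rescaled equations.
\end{step}

A function $\psi=\sqrt{1-\varrho}\,e^{i\phi}$ with $\varrho<1$ solves \eqref{GP} if $(\varrho,\phi)$ is a critical point of
$$\int_{\R^3}\Big(\frac{|\nabla\varrho|^2}{8(1-\varrho)}+\frac{1-\varrho}2|\nabla\phi|^2+\frac{\varrho^2}4-\frac c2\varrho\,\partial_1\phi\Big).$$
We write $c^2=2/(1+\eps^2)$ and $\beta=2\eps^2/3$, and we set
$$\varrho(x)=\beta\,\eta(c\eps x_1,c\eps^2x_\perp),\qquad\phi(x)=\frac\eps3\,\varphi(c\eps x_1,c\eps^2x_\perp).$$
Let $\nabla_\eps=(\partial_1,\eps\nabla_\perp)$ and $W=\nabla_\eps\varphi$. Up to a positive factor, the functional becomes
$$I_\eps(\eta,W)=\int_{\R^3}\Big(\frac{|W-\eta e_1|^2}{2\eps^2}+\frac{\eta^2}2+\frac{|\nabla_\eps\eta|^2}{2(1-\beta\eta)}-\frac13\eta|W|^2\Big).$$
Let $\xi_\eps=(\xi_1,\eps\xi_\perp)$, and consider the Fourier multipliers
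$$\Pi_\eps=\frac{\xi_\eps\otimes\xi_\eps}{|\xi_\eps|^2},\qquad T_\eps=\Big(1+|\xi_\eps|^2+\frac{|\xi_\perp|^2}{|\xi_\eps|^2}\Big)^{-1/2}.$$
The fields $W\in L^2$ of the form $\nabla_\eps\varphi$ make up the range of $\Pi_\eps$. Note that $\Pi_0=e_1\otimes e_1$ and $T_0^2=\widehat K$.

For $p\in\cP_n$, we seek $(\eta,W,\lambda)$ such that $\partial_WI_\eps=0$ on the range of $\Pi_\eps$, $\partial_\eta I_\eps=\lambda\cdot G$, and $\int_\Omega G\eta=a$. With $\eta=T_\eps f$, these conditions read
\begin{gather}
W=\Pi_\eps(\eta e_1+\beta\eta W),\label{eqW}\\
\begin{gathered}
f=T_\eps\Big[\frac{|W|^2}3+\frac23e_1\cdot\Pi_\eps(\eta W)+\beta\,\nabla_\eps\cdot\Big(\frac{\eta\nabla_\eps\eta}{1-\beta\eta}\Big)-\frac{\beta|\nabla_\eps\eta|^2}{2(1-\beta\eta)^2}+\lambda\cdot G\Big],\\
\int_\Omega G\,T_\eps f=a.
\end{gathered}\label{eqf}
\end{gather}

\begin{step}
Solution of the constrained problem for $\eps$ small.
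\end{step}

We claim that, uniformly in $\xi$,
\begin{equation}\label{mult}
\jp{\xi_\eps}T_\eps\leq1,\qquad T_\eps|\Pi_\eps-\Pi_0|+|T_\eps-T_0|\leq A\eps.
\end{equation}
The first bound is clear. Let $\vartheta=\eps|\xi_\perp|/|\xi_\eps|$. Then $|\Pi_\eps-\Pi_0|\leq A\vartheta$, and both $T_\eps$ and $T_0$ are at most $\eps/\vartheta$. It only remains to bound $T_\eps-T_0$ when $\vartheta\leq1/2$. In this case, the identity $\xi_1^2=(1-\vartheta^2)|\xi_\eps|^2$ gives $|T_\eps-T_0|\leq A\vartheta^2T_\eps\leq A\eps$.

We work in the algebra $H^2(\R^3)$. For $f$ bounded and $\eps$ small, equation \eqref{eqW} is solved by a Neumann series, and $W=(T_0f)e_1+O(\eps)$ by \eqref{mult}. We insert this into \eqref{eqf}. The resulting system preserves the $\Gamma_n$-invariance of $f$, since then $W\circ\sigma=\sigma W$ and $W\circ\gamma_n=-\gamma_nW$. By \eqref{mult}, it converges as $\eps\to0$, in the $C^1$ sense on bounded sets, to the system
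\begin{equation}\label{eq0}
f=T_0\big[(T_0f)^2+\lambda\cdot G\big],\qquad\int_\Omega G\,T_0f=a.
\end{equation}
By Lemma \ref{L4}, the solution of Proposition \ref{P4} gives a solution $f=T_0F\in H^2$ of \eqref{eq0}, which depends continuously on $p$.

The linearisation of \eqref{eq0} at this solution is a compact perturbation of the identity, because $T_0(\xi)\to0$ at infinity and $u$ decays with its derivatives. Let $(\tilde f,\nu)$ be in its kernel. Then $w=T_0\tilde f$ is bounded and solves $w=K*(2uw+\nu\cdot G)$. This gives first $w=O(\jp x^{-2})$, and then $w\in X$. By Proposition \ref{P4}, $(w,\nu)=0$. The linearisation is therefore invertible.

Since $\cP_n$ is compact, the implicit function theorem solves \eqref{eqW}--\eqref{eqf} for all small $\eps$ and all $p\in\cP_n$. The solution $(\eta_\eps,W_\eps,\lambda_\eps)$ is smooth in $p$. Moreover, $\eta_\eps\to u$ in $H^2$ and $\lambda_\eps\to\lambda$, uniformly in $p$.

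\begin{step}
Removal of the multipliers.
\end{step}

Let $E_\eps(p)=I_\eps(\eta_\eps,W_\eps)/2n$. As in \eqref{dE},
$$dE_\eps=\lambda_\eps\cdot\Big(da-\int_\Omega\eta_\eps\,dG\Big),$$
so $dE_\eps\to dE$ uniformly on $\cP_n$. Being of saddle type is a closed condition. By Proposition \ref{P5}, $dE_\eps$ is thus not of saddle type on the boundary when $\eps$ is small. By Lemma \ref{L5}, $E_\eps$ has an interior critical point. The linear map $\lambda_\eps\mapsto dE_\eps$ is close to the invertible map \eqref{partials}, so $\lambda_\eps=0$ at this point.

The corresponding function $\psi$ does not vanish, since $\beta\eta_\eps=O(\eps^2)$. It has finite energy, since $\eta_\eps$, $\nabla_\eps\eta_\eps$ and $W_\eps$ belong to $H^2$. It is a bounded weak solution of \eqref{GP}, so it is smooth.

The scaling commutes with $\Gamma_n$ and with the rotations about the axis $x_1$. Since $\eta_\eps$ is uniformly close to $u$, the first inequality in \eqref{final} shows, as in the proof of Theorem \ref{T1}, that $|\psi|$ is not axisymmetric.

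Finally, given $k$, choose $n_1<\dots<n_k$ so that the intervals $[n_i/A,An_i]$ in \eqref{final} are disjoint. For $c$ close enough to $\sqrt2$, the $k$ corresponding solutions have distinct values of $\int(1-|\psi|^2)^2$. This quantity is invariant under isometries and phase shifts, which completes the proof.
\end{proof}

\end{document}
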